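\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \vphi {\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On nearly unconditional sections of high-dimensional convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K \subset \RR^n$ be a convex body with the origin in its interior. We prove that $K$ has a section of dimension $n^{c(\eps)}$ which is unconditional up to a factor of $1+\eps$. In particular, every $n$-dimensional normed space has a subspace of polynomial dimension with an almost $1$-unconditional basis. If the section is also required to be nearly invariant under permutations of the coordinates, then a power of $n$ is out of reach: the largest dimension that can be guaranteed is $n^{\Theta(1/\log\log n)}$.
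\end{abstract}

\section{Introduction}

This paper is about the symmetries that are present in sections of every high-dimensional convex body. Klartag \cite{K} proved that a non-degenerate probability measure on $\RR^n$ has a nearly radial $k$-dimensional marginal when $n \geq (C/\eps)^{Ck}$, and recalled Milman's conjecture that the same bound holds in Dvoretzky's theorem. This conjecture was recently proved by Klartag and Moshe \cite{KM}. In both results $k$ is logarithmic in $n$, and this cannot be helped, because of the uniform measure on a basis and because of the cube. These two examples are far from round, yet they have many symmetries of a simpler kind. Which symmetries can be guaranteed when $k$ is a power of $n$?

Let $K \subset \RR^n$ be a convex body with the origin in its interior, and write $\|x\| = \inf \{ t > 0 \, ; \, x \in tK \}$ for its gauge. We do not assume that $K = -K$, so $\|x\|$ may differ from $\|-x\|$.

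\begin{definition} Let $D \geq 1$ and let $E \subseteq \RR^n$ be a $k$-dimensional subspace. The section $K \cap E$ is ``$D$-symmetric'' if $E$ has a basis $y_1,\ldots,y_k$ such that
\begin{equation}
\Big\| \sum_{j=1}^k s_j a_{\pi(j)} y_j \Big\| \leq D \, \Big\| \sum_{j=1}^k a_j y_j \Big\|
\label{eq_def}
\end{equation}
for all $a \in \RR^k$, all signs $s_j = \pm 1$ and all permutations $\pi$. The section is ``$D$-unconditional'' if $E$ has a basis for which (\ref{eq_def}) holds when $\pi$ is the identity.
\end{definition}

Thus a $D$-symmetric section is within a factor $D$ of a body with the symmetries of the cube, and a $D$-unconditional section is within a factor $D$ of a body with the symmetries of a box. Our main result is the following.

\begin{theorem} There is a universal constant $C > 0$ with the following property. Let $0 < \eps < 1/2$ and let $k, n$ be positive integers with
$$ n \geq (k/\eps)^{C |\log \eps| / \eps}. $$
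Then every convex body $K \subset \RR^n$ with the origin in its interior has a $k$-dimensional section that is $(1+\eps)$-unconditional.
\label{thm_unc}
\end{theorem}

For fixed $\eps$, the section has dimension $n^{c(\eps)}$. It is in particular nearly centrally-symmetric. Polynomial growth is the correct one: Gluskin, Litvak and Tomczak-Jaegermann \cite{GLT} constructed a convex body with no nearly centrally-symmetric projection of rank larger than $C \sqrt{n \log n}$, so by polarity the exponent cannot exceed $1/2$. For normed spaces, see also Figiel and Johnson \cite{FJ}.

Permutations turn out to be more expensive than reflections, and we determine by how much.

\begin{theorem} There is a universal constant $C > 0$ with the following property. Let $0 < \eps < 1/2$ and let $k \geq 3$ and $n$ be integers with
$$ n \geq (k/\eps)^{C \left( \log \log k \, + \, |\log \eps| / \eps \right)}. $$
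Then every convex body $K \subset \RR^n$ with the origin in its interior has a $k$-dimensional section that is $(1+\eps)$-symmetric.
\label{thm_sym}
\end{theorem}

\begin{theorem} For every sufficiently large $n$ there is a $1$-unconditional convex body $K \subset \RR^n$ for which no section of dimension at least $n^{C / \log \log n}$ is $\exp(\sqrt{\log n})$-symmetric. Here $C > 0$ is a universal constant.
\label{thm_ex}
\end{theorem}

Consequently, for any fixed $D > 1$ and all $n \geq n_0(D)$, the largest $k$ such that every $n$-dimensional convex body has a $k$-dimensional $D$-symmetric section satisfies
$$ n^{c/\log \log n} \leq k \leq n^{C / \log \log n}, $$
with universal constants $c, C > 0$.

\medskip The quantitative study of unconditional and symmetric sequences in finite-dimensional normed spaces was initiated by Amir and Milman \cite{AM1, AM2} and continued by Gowers \cite{G1, G2, G3}. These works give symmetric block bases of polynomial length under additional hypotheses, such as proximity to $\ell_p^n$ or fast growth of random sums. They also contain examples that limit the length of symmetric block bases of a prescribed basis; Theorem \ref{thm_ex} concerns all subspaces. For a general normed space, Alon and Milman \cite{AlM} proved that there is an almost isometric copy of either $\ell_2^k$ or $\ell_\infty^k$ with $k \geq \exp(c(\eps) \sqrt{\log n})$, and Talagrand \cite{T} simplified and sharpened their embedding theorem for $\ell_\infty^k$. As far as we know, $\exp(c(\eps)\sqrt{\log n})$ was the best general lower bound in both of our problems.

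\medskip Let us describe the proofs. They are organized around a number $W(m)$, which measures how close $m$ vectors can come to behaving like the unit vector basis of $\ell_\infty^m$. Section \ref{sec2} collects three known tools: the blocking argument of James \cite{J}, Talagrand's estimate for random subsets \cite{T}, and the method of Amir and Milman, which produces symmetries from random blocks by concentration of measure. Concentration is available when the blocks are much longer, in the gauge of $K$, than any short signed sum of the vectors from which they are built. When it is not available, the short sums are useful in their own right. In Section \ref{sec3} we turn this alternative into an inequality which says that, in the absence of symmetric sections, $W(m)$ is squared whenever $m$ is multiplied by $k^9$. This is the source of the $\log \log$ in Theorem \ref{thm_sym}.

For Theorem \ref{thm_unc} we are free to choose the blocks, and the difficulty is that a long signed sum may become short when its signs are randomized. In Section \ref{sec4} we construct a sequence of vectors for which this never happens. They are independent, sparse, sub-Gaussian combinations of the original vectors. They have so much entropy that a functional which is selected by looking at some of them almost annihilates all of the others. The two positive theorems are deduced in Section \ref{sec5}. The example of Theorem \ref{thm_ex}, an iterated $\ell_p$-sum with exponents $2, 4, 8, \ldots$, is analyzed in Section \ref{sec6}.

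\medskip The letters $c, C$ denote positive universal constants which may vary from line to line, while $C_0$ keeps its value. We write $|\cdot|$ for the Euclidean norm, $x \cdot y$ for the scalar product and $\# B$ for the cardinality of $B$. The polar body $K^\circ$ is the set of all linear functionals $\vphi$ with $\vphi \leq 1$ on $K$, so that $\|x\| = \max_{\vphi \in K^\circ} \vphi(x)$. The letter $s$ is reserved for signs, and random signs are always independent and uniform.

\section{Random signs and random subsets}
\label{sec2}

The body $K$ and the number $0 < \eps < 1/2$ are fixed until the end of Section \ref{sec5}. A {\it system} is a finite family $(x_i)_{i \in I}$ of vectors with $\|x_i\| \geq 1$ for all $i$. For $\vphi \in K^\circ$ we abbreviate $\vphi_i = \vphi(x_i)$. For $B \subseteq I$ set
$$ w(B) = \max_{s_i = \pm 1} \Big\| \sum_{i \in B} s_i x_i \Big\| = \max_{\vphi \in K^\circ} \sum_{i \in B} |\vphi_i|, \qquad \lambda(B) = \EE \Big\| \sum_{i \in B} s_i x_i \Big\|, $$
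where the expectation is over random signs. Clearly $w$ is monotone, $w(B) \geq 1$ when $B \neq \emptyset$, and $\| \sum_i a_i x_i \| \leq w(I) \max_i |a_i|$. Define
$$ W(m) = \min \{ w(I) \, ; \, (x_i)_{i \in I} \text{ is a system with } \# I = m \}. $$
The minimum is attained by compactness, and $W$ is non-decreasing. Our first lemma is the argument of James \cite{J}, together with a pairing that compensates for the lack of central symmetry.

\begin{lemma} \begin{enumerate}
\item[(a)] If $B_1,\ldots,B_m$ are disjoint subsets of a system and $w(B_j) \geq a > 0$ for all $j$, then $w(B_1 \cup \ldots \cup B_m) \geq a W(m)$. In particular, $W(m_1 m_2) \geq W(m_1) W(m_2)$.
\item[(b)] If $W(2k) \leq 1 + \eps/3$, then $K$ has a $k$-dimensional $(1+\eps)$-symmetric section.
\end{enumerate}
\label{lem_james}
\end{lemma}

\emph{Proof:} For (a), choose signs with $\| \sum_{i \in B_j} s_i x_i \| \geq a$ for all $j$. These $m$ sums, divided by $a$, form a system. Every signed sum of this system has gauge at most $w(\cup_j B_j)/a$.

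For (b), let $x_1,\ldots,x_{2k}$ be a system with $w \leq 1 + \eps/3$, and set $y_j = x_{2j-1} - x_{2j}$. For each $i$ there is $\vphi \in K^\circ$ with $\vphi_i \geq 1$, and then $\sum_{i' \neq i} |\vphi_{i'}| \leq \eps/3$. When $\sum_j a_j y_j$ is expanded in terms of the $x_i$'s, one of the coefficients equals $\max_j |a_j|$. Hence
$$ (1 - \eps/3) \max_j |a_j| \leq \Big\| \sum_j a_j y_j \Big\| \leq (1 + \eps/3) \max_j |a_j|, $$
and (b) follows. \hfill $\square$

\medskip A {\it random subset of density $p$} contains each element independently with probability $p$. We shall use the fact that if its expected size is at least an integer $m$, then its size is at least $m$ with probability at least $1/2$. The next lemma is taken from Talagrand \cite{T}.

\begin{lemma} If $R$ is a random subset of density $p$ of a system $I$, then
$$ \EE w(R) \leq p \, w(I) + 2 \, \EE \lambda(R). $$
\label{lem_sel}
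\end{lemma}

\emph{Proof:} Let $\delta_i$ be the indicator of the event $i \in R$. By symmetrization,
$$ \EE w(R) \leq p \, w(I) + \EE \max_{\vphi} \sum_i (\delta_i - p) |\vphi_i| \leq p \, w(I) + 2 \, \EE \max_{\vphi} \sum_i s_i \delta_i |\vphi_i|. $$
By the contraction principle \cite[Section 4.5]{LT}, removing the absolute values does not decrease the last expectation. \hfill $\square$

\medskip We call a system {\it $(\alpha, \sigma)$-split} if for each $\vphi \in K^\circ$ the vector $(\vphi_i)_{i \in I}$ can be written as $\vphi' + \vphi''$, where $\sum_i |\vphi'_i| \leq \alpha$ and $|\vphi''| \leq \sigma$. Let $u$ be a positive integer. We claim that
\begin{equation}
w(B) \leq \theta \ \text{ whenever } \# B \leq u \qquad \Longrightarrow \qquad I \text{ is } \big( \theta, w(I)/\sqrt{u} \big)\text{-split}.
\label{eq_split}
\end{equation}
Indeed, let $\vphi'$ consist of the $u$ coordinates of largest absolute value. The remaining coordinates are bounded by $w(I)/u$, and their absolute values sum to at most $w(I)$.

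We need Talagrand's concentration inequality \cite[Section 4.2]{L}: If $g: \RR^N \to \RR$ is convex and $\sigma$-Lipschitz, and the random vector $X$ has independent coordinates in $[-b,b]$, then for $a > 0$,
\begin{equation}
\PP \left( |g(X) - \EE g(X)| \geq a \right) \leq C \exp \left( -c a^2 / (b \sigma)^2 \right).
\label{eq_tal}
\end{equation}

\begin{lemma} Set $A = C_0/\eps$, where $C_0$ is a sufficiently large universal constant. Let $k \geq 1/\eps$, let $(x_i)_{i \in I}$ be an $(\alpha,\sigma)$-split system, and denote $\Lambda = A (\alpha + k \sigma)$.
\begin{enumerate}
\item[(a)] If there are disjoint $B_1,\ldots,B_k \subseteq I$ with $\lambda(B_j) \geq \Lambda$ for all $j$, then $K$ has a $k$-dimensional $(1+\eps)$-unconditional section.
\item[(b)] If $\EE \lambda(R) \geq \Lambda$ for a random subset $R \subseteq I$ of density $p \leq 1/k$, then $K$ has a $k$-dimensional $(1+\eps)$-symmetric section.
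\end{enumerate}
\label{lem_conc}
\end{lemma}

\emph{Proof:} Let $e_1,\ldots,e_k$ be the standard basis of $\RR^k$. We define independent random vectors $\xi_i \in \RR^k \ (i \in I)$. In case (a), set $\xi_i = s_i e_j$ for $i \in B_j$, with random signs, and $\xi_i = 0$ for the other indices. In case (b), let $\xi_i$ equal each of $\pm e_1,\ldots,\pm e_k$ with probability $p/2$, and zero with the remaining probability. For $a \in \RR^k$ write
$$ Ta = \sum_{i \in I} (\xi_i \cdot a) x_i, \qquad N(a) = \EE \| Ta \|. $$
The function $N$ is sublinear. It is invariant under changes of signs, and in case (b) also under permutations. Since $N(e_j) \geq \Lambda$, it is a norm and $N(a) \geq \Lambda \max_j |a_j|$.

Fix a splitting of each $\vphi \in K^\circ$, and set $g(z) = \sup_{\vphi} \vphi'' \cdot z$ for $z \in \RR^I$. This function is convex and $\sigma$-Lipschitz. Suppose that $N(a) = 1$. The coordinates of $X = (\xi_i \cdot a)_{i \in I}$ are independent and bounded by $1/\Lambda$, so $\|Ta\|$ differs from $g(X)$ by at most $\alpha/\Lambda \leq \eps/C_0$. Put $\delta = \eps/10$. By (\ref{eq_tal}),
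$$ \PP \left( \big| \|Ta\| - 1 \big| > \delta \right) \leq C \exp(-c \, C_0^2 k^2). $$
The unit sphere of $N$ has a $\delta$-net, in the norm $N$, with at most $(3/\delta)^k \leq (30k)^k$ points. Hence there is a realization of $T$ with $| \|Ta\| - 1 | \leq \delta$ on the entire net. For this $T$, let $M$ be the maximum of $\|Ta\|$ on the unit sphere of $N$. The triangle inequality gives $M \leq 1 + \delta + \delta M$, and it shows that the minimum is at least $1 - \delta - \delta M$. The ratio of the maximum to the minimum is thus at most $(1+\delta)/(1-3\delta) \leq 1 + \eps$. The vectors $y_j = T e_j$ form the required basis. \hfill $\square$

\section{Bodies without symmetric sections}
\label{sec3}

In this section $k$ is an integer with $k \geq 100 A$, where $A = C_0/\eps$ is as in Lemma \ref{lem_conc}. We may assume that $C_0 \geq 10^3$. We work under the hypothesis
\begin{equation}
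n \geq k^2, \ \text{ and $K$ has no $k$-dimensional $(1+\eps)$-symmetric section.}
\label{eq_hyp}
\end{equation}
The first consequence is that $W$ is neither very small nor very large.

\begin{lemma} Assume (\ref{eq_hyp}).
\begin{enumerate}
\item[(a)] There is an integer $m_0 \leq k^{C |\log \eps| / \eps}$ with $W(m_0) > 32 A$.
\item[(b)] $W(m) \leq k^2$ for all $m \leq \sqrt{n}/4$.
\end{enumerate}
\label{lem_range}
\end{lemma}

\emph{Proof:} By Lemma \ref{lem_james} we have $W((2k)^r) \geq (1 + \eps/3)^r$ for all $r \geq 1$, and (a) follows.

For (b) we apply the Dvoretzky--Rogers lemma \cite[Section 3]{MS} to $K \cap (-K)$. It gives a Euclidean structure in which $\|x\| \leq |x|$ for all $x$, and $\lfloor n/2 \rfloor$ orthonormal vectors $e_i$ with $\max \{ \|e_i\|, \|-e_i\| \} \geq 1/4$. For a suitable choice of signs, the vectors $x_i = \pm 4 e_i$ form a system. It is $(0,4)$-split, and $w(I) \leq 4 \sqrt{n}$. Let $R \subseteq I$ be a random subset of density $p = 1/\sqrt{n} \leq 1/k$. Lemma \ref{lem_conc}(b) and (\ref{eq_hyp}) imply that $\EE \lambda(R) \leq 4kA$. Since $\# R \geq m$ with probability at least $1/2$, Lemma \ref{lem_sel} yields
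$$ W(m) \leq 2 \, \EE w(R) \leq 8 + 16 k A \leq k^2. $$
\hfill $\square$

\medskip Lemma \ref{lem_james}(a) shows that $W(m)$ is at least squared when $m$ is squared. Under (\ref{eq_hyp}), it is enough to multiply $m$ by a fixed power of $k$.

\begin{lemma} Assume (\ref{eq_hyp}), and let $m \geq 1$ be an integer with $k^9 m \leq \sqrt{n}/4$. Then
$$ W(k^9 m) \geq \frac{W(m)^2}{16 A}. $$
\label{lem_square}
\end{lemma}

\emph{Proof:} Let $I$ be a system of $k^9 m$ vectors with $w(I) = W(k^9 m)$. Then $w(I) \leq k^2$ by Lemma \ref{lem_range}(b). Put $\theta = W(m)/(16A)$, and call $B \subseteq I$ heavy if $\# B \leq k^8$ and $w(B) \geq \theta$. If there are $m$ disjoint heavy sets, then $w(I) \geq \theta W(m)$ by Lemma \ref{lem_james}(a), as desired.

Suppose that there are not, and remove from $I$ a maximal family of disjoint heavy sets. The remainder $I'$ has at least $k^9 m/2$ elements and contains no heavy set. By (\ref{eq_split}) it is $(\theta, k^{-2})$-split. Let $R \subseteq I'$ be a random subset of density $k^{-3}$. Then $\# R \geq m$ with probability at least $1/2$, so $\EE w(R) \geq W(m)/2$. By Lemma \ref{lem_sel},
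$$ \EE \lambda(R) \geq \frac{1}{2} \left( \frac{W(m)}{2} - \frac{1}{k} \right) \geq \frac{W(m)}{8} \geq A \left( \theta + \frac{1}{k} \right). $$
Lemma \ref{lem_conc}(b) now contradicts (\ref{eq_hyp}). \hfill $\square$

\section{Sparse sub-Gaussian vectors}
\label{sec4}

Lemma \ref{lem_james}(a) supplies sets for which $w$ is large, whereas Lemma \ref{lem_conc}(a) requires sets for which $\lambda$ is large. In this section we construct a system in which the two are comparable on {\it every} subset. Hypothesis (\ref{eq_hyp}) is not used here.

\begin{proposition} Let $\ell$ be an integer exceeding a certain universal constant. Suppose that
$$ W(\ell) \geq 2 \cdot 10^4 \qquad \text{and} \qquad W(\ell^{100}) \leq \ell. $$
Then there is a system $z_1,\ldots,z_\ell$ with $w(\{1,\ldots,\ell\}) \leq 2100 \, W(\ell^{100})$, such that
$$ \lambda(B) \geq w(B)/4 \qquad \text{for all } B \subseteq \{1,\ldots,\ell\}. $$
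\label{prop_main}
\end{proposition}

We begin with a general observation: Any bounded random vector becomes sub-Gaussian after a moderate change of density.

\begin{lemma} Let $\beta, t >0$, and let $\nu_0$ be a finitely supported probability measure on $\{ z \in \RR^N \, ; \, |z|^2 \leq t \}$. Then there is a probability measure $\nu \leq e^{\beta t} \nu_0$ such that, if $Y$ and $Y'$ are independent with law $\nu$, then
$$ \PP \left( |(Y - Y') \cdot v| \geq a \right) \leq 2 \exp \left( -\frac{\beta a^2}{2 |v|^2} \right) \qquad \text{for all } a > 0, \ 0 \neq v \in \RR^N. $$
\label{lem_tilt}
\end{lemma}

\emph{Proof:} The function $G(y) = \int e^{-\beta |z - y|^2} d\nu_0(z)$ attains its maximum at some point $y_0$, and $G(y_0) \geq G(0) \geq e^{-\beta t}$. Let $\nu$ have density $e^{-\beta |z - y_0|^2} / G(y_0)$ with respect to $\nu_0$. Then $\nu \leq e^{\beta t} \nu_0$, and for every $v$,
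$$ \int e^{(z - y_0) \cdot v} d\nu(z) = e^{|v|^2/(4\beta)} \, \frac{G(y_0 + v/(2\beta))}{G(y_0)} \leq e^{|v|^2/(4 \beta)}. $$
Hence $\EE e^{(Y - Y') \cdot v} \leq e^{|v|^2/(2\beta)}$ for all $v$, and the tail bound follows from Markov's inequality. \hfill $\square$

\medskip For the rest of this section $\ell$ is as in Proposition \ref{prop_main}, and $(x_i)_{i \in I}$ is a system of $\ell^{100}$ vectors with $w(I) = W(\ell^{100}) \leq \ell$. Put $u = \ell^{50}$. For a non-empty set $J \subseteq I$ define
\begin{align*}
\theta(J) & = \max \{ w(B) \, ; \, B \subseteq J, \ \# B \leq u \}, \\
F(J) & = \max \{ w(B) \, ; \, B \subseteq J, \ \# B \leq \lceil \ell^{-10} \# J \rceil \}.
\end{align*}
Both functions are monotone, with values in $[1,\ell]$. Fix a non-empty $J \subseteq I$ that minimizes $F(J) \theta(J) / \sqrt{\# J}$, and abbreviate
$$ F = F(J), \qquad \theta = \theta(J), \qquad t = \lceil \ell^{-10} \# J \rceil. $$

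\begin{lemma} We have $\ell^{86} \leq t \leq \ell^{90}$ and $F \geq 10^4 \, \theta$. Moreover, for any non-empty $J' \subseteq J$,
\begin{equation}
F(J') \geq F \sqrt{\# J' / \# J}.
\label{eq_reg}
\end{equation}
\label{lem_reg}
\end{lemma}

\emph{Proof:} Comparing $J$ with $I$ we get $1/\sqrt{\# J} \leq \ell^2 / \ell^{50}$. Thus $\ell^{96} \leq \# J \leq \ell^{100}$, and the bounds on $t$ follow. Comparing $J$ with $J'$ we get
$$ F(J') \theta(J') \geq F \theta \sqrt{\# J'/\# J}. $$
By monotonicity this implies (\ref{eq_reg}), and also $\theta(J') \geq \theta \sqrt{\# J'/\# J}$. In particular $\theta(J') \geq \theta/2$ whenever $\# J' \geq \# J/4$. We may therefore select, one after the other, $\ell$ disjoint subsets of $J$ of size at most $u$, on each of which $w \geq \theta/2$. Their union has at most $\ell u \leq t$ elements. By Lemma \ref{lem_james}(a), $F \geq W(\ell) \theta / 2 \geq 10^4 \theta$. \hfill $\square$

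\medskip For $z \in \RR^J$ write $x(z) = \sum_{i \in J} z(i) x_i$.

\begin{lemma} Let $J' \subseteq J$ satisfy $\# J' \geq \# J/2$. Then there is a random vector $Z$ with values in $\{ 0, \pm 1, \pm 2 \}^J$, which vanishes outside $J'$ and has at most $t$ non-zero coordinates, such that
\begin{enumerate}
\item[(i)] $\PP( \| x(Z) \| < F/50) \leq e^{-\ell}$;
\item[(ii)] $\PP( |Z \cdot v| \geq 1/\ell) \leq 2 e^{-\ell^2/2}$ for every $v \in \RR^J$ with $|v| \leq \ell^{-24}$.
\end{enumerate}
\label{lem_Z}
\end{lemma}

\emph{Proof:} Set $p = 10^{-3}$, and let $R$ be a uniformly distributed subset of $J'$ of cardinality $\lceil p \, \# J \rceil$. Since $\# R / \# J' \leq 3p$,
\begin{equation}
\PP( U \subseteq R) \leq (3p)^{\# U} \qquad \text{for all } U \subseteq J.
\label{eq_spread}
\end{equation}
According to (\ref{eq_reg}), with each value of $R$ we may associate a vector $z_R \in \{0, \pm 1\}^J$, supported on at most $2pt$ elements of $R$, with
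\begin{equation}
\| x(z_R) \| \geq \sqrt{p} \, F \geq 3F/100.
\label{eq_long}
\end{equation}
Let $\nu_0$ be the law of $z_R$. We claim that a fixed functional is very unlikely to detect this length: For every $\vphi \in K^\circ$,
\begin{equation}
\nu_0 \left( \{ z \, ; \, \vphi(x(z)) > F/100 \} \right) \leq e^{-u}.
\label{eq_unlikely}
\end{equation}
To see this, arrange the numbers $|\vphi_i| \ (i \in J)$ in decreasing order. Let $H_1$ consist of the first $u$ indices, $H_2$ of the next $t - u$ indices, and $H_3$ of the rest. The contribution of $H_1$ to $\vphi(x(z_R))$ is at most $\theta$. On $H_3$ we have $|\vphi_i| \leq F/t$, so its contribution is at most $2pF$. On $H_2$ we have $|\vphi_i| \leq \theta/u$ and $\sum_{i \in H_2} |\vphi_i| \leq F$. Put $\Sigma = \sum_{i \in H_2 \cap R} |\vphi_i|$ and $b_i = e^{u |\vphi_i|/\theta} - 1$, so that $b_i \leq 2 u |\vphi_i|/\theta$ on $H_2$. Expanding the product and using (\ref{eq_spread}),
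$$ \EE e^{u \Sigma/\theta} = \EE \prod_{i \in H_2 \cap R} (1 + b_i) \leq \prod_{i \in H_2} (1 + 3p b_i) \leq e^{6 p F u/\theta}. $$
Thus $\Sigma \leq 6pF + \theta$ with probability at least $1 - e^{-u}$. In this event $\vphi(x(z_R)) \leq 2 \theta + 8pF \leq F/100$, and (\ref{eq_unlikely}) is proved.

Apply Lemma \ref{lem_tilt} to $\nu_0$ with $\beta = \ell^{-44}$, and set $Z = Y - Y'$. Then $Z$ has at most $4pt \leq t$ non-zero coordinates, and (ii) holds. For (i), condition on $Y$ and choose $\vphi \in K^\circ$ with $\vphi(x(Y)) \geq 3F/100$, as we may by (\ref{eq_long}). Since $\nu \leq e^{\beta t} \nu_0$, we learn from (\ref{eq_unlikely}) that $\vphi(x(Y')) \leq F/100$, except with probability
$$ e^{\beta t - u} \leq \exp(\ell^{46} - \ell^{50}) \leq e^{-\ell}. $$
Outside this exceptional event, $\|x(Z)\| \geq \vphi(x(Y)) - \vphi(x(Y')) \geq F/50$. \hfill $\square$

\medskip \emph{Proof of Proposition \ref{prop_main}:} We define the laws of independent random vectors $Z_1,\ldots,Z_\ell$ recursively. Set $J_1 = J$. Let $Z_j$ be given by Lemma \ref{lem_Z} with $J' = J_j$, and put
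$$ J_{j+1} = J_j \setminus \{ i \, ; \, \PP( Z_j(i) \neq 0) \geq \ell^{-6} \}. $$
The sets $J_j$ are deterministic. At most $t \ell^6$ indices are removed at each step, and $t \ell^7 \leq \# J/2$, so the lemma is applicable at every step. We now list three events.

\medskip First, by Lemma \ref{lem_Z}(i), except with probability $\ell e^{-\ell}$,
\begin{equation}
\| x(Z_j) \| \geq F/50 \qquad \text{for all } j.
\label{eq_ev1}
\end{equation}

Second, for each $i \in J$ there is at most one $j$ with $\PP(Z_j(i) \neq 0) \geq \ell^{-6}$. The probability that $21$ of the other vectors are non-zero at $i$ is at most $(\ell \cdot \ell^{-6})^{21} = \ell^{-105}$. Hence, except with probability $\ell^{-5}$,
\begin{equation}
\sum_{j=1}^{\ell} |Z_j(i)| \leq 42 \qquad \text{for all } i \in J.
\label{eq_ev2}
\end{equation}

Third, for each set $S \subseteq \{1,\ldots,\ell\}$ and each $s \in \{\pm 1\}^S$, choose a functional $\vphi = \vphi^{S,s} \in K^\circ$, depending only on $(Z_j)_{j \in S}$, with
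$$ \vphi \Big( \sum_{j \in S} s_j x(Z_j) \Big) = \Big\| \sum_{j \in S} s_j x(Z_j) \Big\|. $$
By (\ref{eq_split}) the system $J$ is $(\theta, \ell^{-24})$-split, and we fix a splitting $\vphi' + \vphi''$ of every functional. If $j \notin S$ then $Z_j$ is independent of $\vphi^{S,s}$. By Lemma \ref{lem_Z}(ii), except with probability $2 \ell \, 3^{\ell} e^{-\ell^2/2}$,
\begin{equation}
|Z_j \cdot (\vphi^{S,s})''| \leq 1/\ell \qquad \text{for all } S, s \text{ and all } j \notin S.
\label{eq_ev3}
\end{equation}

\medskip Since $\ell$ is large, there is a realization satisfying (\ref{eq_ev1}), (\ref{eq_ev2}) and (\ref{eq_ev3}). Set $z_j = (50/F) \, x(Z_j)$. These vectors form a system by (\ref{eq_ev1}). By (\ref{eq_ev2}), each of their signed sums has gauge at most $2100 \, w(I)/F \leq 2100 \, W(\ell^{100})$. From now on $w$ and $\lambda$ refer to the system $(z_j)$.

By (\ref{eq_ev2}) and (\ref{eq_ev3}), for all $S$ and $s$,
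$$ \sum_{j \notin S} |\vphi^{S,s}(z_j)| \leq \frac{50}{F} (42 \theta + 1) \leq \frac{1}{4}, $$
since $1 \leq \theta \leq F/10^4$. Therefore, whenever $S \subseteq B$ and $s \in \{ \pm 1 \}^B$,
\begin{equation}
\Big\| \sum_{j \in S} s_j z_j \Big\| \leq \Big\| \sum_{j \in B} s_j z_j \Big\| + \frac{1}{4}.
\label{eq_supp}
\end{equation}
Let $B \neq \emptyset$, and let $s^* \in \{\pm 1\}^B$ attain $w(B)$. Given $s \in \{\pm 1\}^B$, let $S$ be the set on which $s$ agrees with $s^*$. We apply (\ref{eq_supp}) to $S$ with the signs $s$, and to $B \setminus S$ with the signs $-s$. This gives
$$ w(B) \leq \Big\| \sum_{j \in S} s^*_j z_j \Big\| + \Big\| \sum_{j \in B \setminus S} s^*_j z_j \Big\| \leq \Big\| \sum_{j \in B} s_j z_j \Big\| + \Big\| - \sum_{j \in B} s_j z_j \Big\| + \frac{1}{2}. $$
Averaging over $s$, we obtain $w(B) \leq 2 \lambda(B) + 1/2$. Since $w(B) \geq 1$, the proposition follows. \hfill $\square$

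\section{Proof of the main theorems and some remarks}
\label{sec5}

Restricting a basis as in (\ref{eq_def}) to a subset of its vectors preserves both properties. In proving Theorems \ref{thm_unc} and \ref{thm_sym} we may therefore replace $k$ by $\lceil 100 A k \rceil$, which only affects the constant $C$ in their statements. Thus we assume that $k \geq 100 A$ and $n \geq k^2$. A symmetric section is unconditional, so in both proofs we may also assume (\ref{eq_hyp}). Let $m_0$ be as in Lemma \ref{lem_range}(a).

\medskip \emph{Proof of Theorem \ref{thm_unc}:} Put $\ell = k^{10} m_0$. If $C$ is large enough then $\ell^{100} \leq \sqrt{n}/4$. By Lemma \ref{lem_range},
$$ W(\ell) > 32 A \geq 2 \cdot 10^4 \qquad \text{and} \qquad W(\ell^{100}) \leq k^2 \leq \ell. $$
By increasing $C_0$ we ensure that $\ell$ exceeds the constant from Proposition \ref{prop_main}. We obtain a system of $\ell$ vectors in which $w(B) \leq 2100 k^2 \leq k^3$ and $\lambda(B) \geq w(B)/4$ for all $B$.

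Partition this system greedily into $k^2 m_0$ sets $T_1, T_2, \ldots$ of size $k^8$, where each $T_i$ maximizes $w$ among all sets of this size that avoid $T_1,\ldots,T_{i-1}$. The numbers $w(T_i)$ form a non-increasing sequence in $[1, k^3]$. Cut this sequence into $k$ consecutive runs of length $k m_0$. Since $2^k > k^3$, there is a run in which the last term is at least half of the first. Write $\theta \geq 1$ for the first term of this run, and $U$ for the union of its sets.

By the greedy choice, $w(B) \leq \theta$ for all $B \subseteq U$ with $\# B \leq k^8$. Hence $U$ is $(\theta, 1/k)$-split, by (\ref{eq_split}). Divide the run into $k$ groups of $m_0$ sets, and let $B_1,\ldots,B_k$ be the unions of these groups. By Lemma \ref{lem_james}(a),
$$ \lambda(B_j) \geq \frac{w(B_j)}{4} \geq \frac{W(m_0) \, \theta}{8} \geq 4 A \theta \geq A (\theta + 1) \qquad (j = 1,\ldots,k). $$
The theorem now follows from Lemma \ref{lem_conc}(a). \hfill $\square$

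\medskip \emph{Proof of Theorem \ref{thm_sym}:} Put $r = \lceil \log_2 \log_2 (k^2) \rceil$. If $C$ is large enough then $k^{9r} m_0 \leq \sqrt{n}/4$. Denote $\rho_j = W(k^{9j} m_0)/(16A)$. Then $\rho_0 > 2$, and $\rho_{j+1} \geq \rho_j^2$ for $j < r$ by Lemma \ref{lem_square}. Hence $\rho_r > 2^{2^r} \geq k^2$, contrary to Lemma \ref{lem_range}(b). Thus (\ref{eq_hyp}) is false, and $K$ has the required section. \hfill $\square$

\medskip {\it Remarks.}
\begin{enumerate}
\item We made no attempt to optimize the exponent in Theorem \ref{thm_unc}, and we do not know its best value. The factor $|\log \eps|/\eps$ enters only through Lemma \ref{lem_range}(a). We also do not know whether the exponent may be chosen independently of $\eps$.

\item Applying the theorems to the polar body, we obtain the same statements for linear images: under the assumptions of Theorem \ref{thm_unc} there is a surjective linear map $T: \RR^n \to \RR^k$ such that $T(K)$ is $(1+\eps)$-unconditional in the standard basis.

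\item There is a consequence for marginals, in the spirit of \cite{K}. Let $1 \leq p \leq \infty$, and let $\mu$ be an absolutely continuous probability measure on $\RR^n$ for which all linear functionals lie in $L^p(\mu)$. Apply Theorem \ref{thm_unc} to the norm $y \mapsto \| x \cdot y \|_{L^p(\mu)}$. We find a marginal of $\mu$ of dimension $n^{c(\eps)}$ on which reflections of the coordinates change the $L^p$-norm of any linear functional by a factor of at most $1+\eps$. The exponent does not depend on $p$.
\end{enumerate}

\section{Iterated $\ell_p$-sums}
\label{sec6}

Let $b \geq 2$ and $H \geq 1$ be integers. Consider the rooted $b$-ary tree of height $H$, whose leaves have height zero, and the space of real functions on its $b^H$ leaves. For a leaf $v$ set $\|x\|_v = |x(v)|$. For a vertex $v$ of height $h \geq 1$ set
$$ \|x\|_v = \Big( \sum_{u \text{ child of } v} \|x\|_u^{2^h} \Big)^{2^{-h}}. $$
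In this section $\| \cdot \|$ is the norm associated with the root. It is the norm of the space
$$ \ell_{2^H}^b \big( \cdots \ell_8^b ( \ell_4^b ( \ell_2^b ) ) \cdots \big), $$
and it is $1$-unconditional. Denote $d_h = b^{2^{-h}}$, so that $d_h = d_{h+1}^2$ and $d_{h+1} \cdots d_H \leq d_h$. Then for $0 \leq h \leq H$,
\begin{equation}
\max_v \|x\|_v \leq \|x\| \leq d_h \max_v \|x\|_v,
\label{eq_height}
\end{equation}
where $v$ runs over the vertices of height $h$. Repeated use of Minkowski's inequality shows that if $v$ has height $h$ and $q \geq 2^h$, then for any vectors $z_j$,
\begin{equation}
\Big( \sum_j \| z_j \|_v^q \Big)^{1/q} \leq \Big\| \Big( \sum_j |z_j|^q \Big)^{1/q} \Big\|_v.
\label{eq_concave}
\end{equation}
Here and below, absolute values and powers of vectors are taken coordinatewise.

\begin{proposition} Let $D \geq 1$, and write $D' = 2^{(H+1)/2} D$ and $L = H+2$. If $D' L^3 \leq d_H$, then the unit ball of $\| \cdot \|$ has no $D$-symmetric section of dimension $b^{14}$.
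\label{prop_ex}
\end{proposition}

\emph{Proof:} Suppose that $y_1,\ldots,y_k$ satisfy (\ref{eq_def}), with $k = b^{14}$. Normalize so that $\max_j \|y_j\| = 1$. Then $\|y_j\| \geq 1/D$ for all $j$. For $S \subseteq \{1,\ldots,k\}$ write $f_S = ( \sum_{j \in S} y_j^2 )^{1/2}$. Khintchine's inequalities, together with Jensen's inequality and with (\ref{eq_concave}) for $q = 2^H$, give
\begin{equation}
2^{-1/2} \| f_S \| \leq \EE \Big\| \sum_{j \in S} s_j y_j \Big\| \leq 2^{H/2} \| f_S \|.
\label{eq_khin}
\end{equation}
By the symmetry of the $y_j$'s,
\begin{equation}
\| f_{S'} \| \leq D' \| f_S \| \qquad \text{whenever } \# S' \leq \# S.
\label{eq_compare}
\end{equation}
Our plan is to choose one set $S$ for which $\|f_S\|$ is small, and to deduce from (\ref{eq_compare}) that only a few of the $y_j$'s are large at any given vertex.

\medskip Let $\Gamma$ be the maximum of $\sum_j |y_j(v)|$ over the leaves $v$. Since $|y_j(v)| \leq 1$, it follows from (\ref{eq_def}), (\ref{eq_khin}) and (\ref{eq_height}) that
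$$ \Gamma \leq \max_s \Big\| \sum_j s_j y_j \Big\| \leq D' \| f_{\{1,\ldots,k\}} \| \leq D' b \sqrt{\Gamma}. $$
As $D' \leq d_H \leq \sqrt{b}$, we conclude that $\Gamma \leq b^3$. For a vertex $v$ of height $h$ define
$$ \mathcal A(v) = \begin{cases} \{ j \, ; \, |y_j(v)| \geq b^{-5} \} & h = 0, \\ \{ j \, ; \, \|y_j\|_v \geq 1/d_h \} & h \geq 1. \end{cases} $$
When $h \geq 1$, let $\mathcal B(v)$ be the union of the sets $\mathcal A(u)$ over the children $u$ of $v$.

A uniformly distributed subset of $\{1,\ldots,k\}$ of size $b^4$ contains $L$ elements of a given set of size at most $b^9$ with probability at most $(b^9 \cdot b^4/k)^L = b^{-L}$. There are fewer than $b^H$ vertices of positive height. Hence we may fix $S$, with $\# S = b^4$, such that for every such vertex $v$,
\begin{equation}
\# \mathcal B(v) \leq b^9 \qquad \Longrightarrow \qquad \# (S \cap \mathcal B(v)) \leq L.
\label{eq_thin}
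\end{equation}
Put $g_v = \max_{j \in S} \|y_j\|_v \leq 1$. We prove by induction on $h = 0,\ldots,H$ that every vertex $v$ of height $h$ satisfies
\begin{equation}
\# \mathcal A(v) \leq b^8 \qquad \text{and} \qquad \| f_S \|_v \leq L^{2 - 2^{-h}} \left( \frac{h+1}{d_h} + g_v \right).
\label{eq_ind}
\end{equation}

For a leaf $v$ we have $\# \mathcal A(v) \leq b^5 \Gamma \leq b^8$. Thus (\ref{eq_thin}) applies at all vertices of height one, and $\#(S \cap \mathcal A(v)) \leq L$. The indices outside $\mathcal A(v)$ contribute at most $b^{-5} \Gamma \leq b^{-2}$ to $f_S(v)^2$. Hence $f_S(v) \leq 1/b + \sqrt{L} \, g_v$, which proves the case $h = 0$.

Now let $h \geq 1$, assume (\ref{eq_ind}) at height $h-1$, and let $v$ have height $h$. Then $\# \mathcal B(v) \leq b^9$, so the set $S_v = S \cap \mathcal B(v)$ has at most $L$ elements. Write $q = 2^h$. For each child $u$ of $v$,
$$ g_u \leq \frac{1}{d_{h-1}} + \Big( \sum_{j \in S_v} \|y_j\|_u^q \Big)^{1/q}. $$
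We insert this into (\ref{eq_ind}) and take the $\ell_q$-norm over the $b$ children. Since $b^{1/q}/d_{h-1} = 1/d_h$,
$$ \|f_S\|_v \leq L^{2 - 2/q} \Big( \frac{h+1}{d_h} + \Big( \sum_{j \in S_v} \|y_j\|_v^q \Big)^{1/q} \Big) \leq L^{2 - 1/q} \left( \frac{h+1}{d_h} + g_v \right). $$
This is the second inequality in (\ref{eq_ind}), for all vertices of height $h$. By (\ref{eq_height}) it implies that $\|f_S\| \leq L^3 d_h$. Let $S' \subseteq \mathcal A(v)$ have at most $b^4$ elements. Using (\ref{eq_concave}), the fact that $q \geq 2$, and (\ref{eq_compare}), we get
$$ \frac{(\# S')^{1/q}}{d_h} \leq \| f_{S'} \|_v \leq D' L^3 d_h \leq d_h^2. $$
Thus $\# S' \leq d_h^{3q} = b^3$. It follows that $\# \mathcal A(v) \leq b^3$, and the induction is complete.

\medskip Finally, $\|y_j\| \geq 1/D \geq 1/d_H$ for all $j$. Hence at the root, $\mathcal A$ contains all $b^{14}$ indices. This contradicts (\ref{eq_ind}). \hfill $\square$

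\medskip \emph{Proof of Theorem \ref{thm_ex}:} Choose $H = \lfloor \frac{1}{4} \log_2 \log n \rfloor$ and $b = \lceil n^{1/H} \rceil$, so that $b^H \geq n$. Let $K$ be the unit ball of the above norm, restricted to the span of $n$ of the coordinates. For $D = \exp(\sqrt{\log n})$ we have
$$ \log (D' L^3) \leq \sqrt{\log n} + C H, \qquad \text{while} \qquad \log d_H \geq \frac{(\log n)^{3/4}}{H}. $$
Proposition \ref{prop_ex} therefore applies when $n$ is large. Since $b^{14} \leq n^{C/\log \log n}$, the theorem follows. \hfill $\square$

\begin{thebibliography}{99}

\bibitem{AlM} Alon, N., Milman, V. D., {\it Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces.} Israel J. Math. 45 (1983), 265--280.

\bibitem{AM1} Amir, D., Milman, V. D., {\it Unconditional and symmetric sets in $n$-dimensional normed spaces.} Israel J. Math. 37 (1980), 3--20.

\bibitem{AM2} Amir, D., Milman, V. D., {\it A quantitative finite-dimensional Krivine theorem.} Israel J. Math. 50 (1985), 1--12.

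\bibitem{FJ} Figiel, T., Johnson, W. B., {\it Large subspaces of $\ell_\infty^n$ and estimates of the Gordon--Lewis constant.} Israel J. Math. 37 (1980), 92--112.

\bibitem{GLT} Gluskin, E. D., Litvak, A. E., Tomczak-Jaegermann, N., {\it An example of a convex body without symmetric projections.} Israel J. Math. 124 (2001), 267--277.

\bibitem{G1} Gowers, W. T., {\it Symmetric block bases in finite-dimensional normed spaces.} Israel J. Math. 68 (1989), 193--219.

\bibitem{G2} Gowers, W. T., {\it Symmetric block bases of sequences with large average growth.} Israel J. Math. 69 (1990), 129--151.

\bibitem{G3} Gowers, W. T., {\it Symmetric sequences in finite-dimensional normed spaces.} Geometry of Banach spaces (Strobl, 1989), London Math. Soc. Lecture Note Ser. 158, Cambridge Univ. Press, 1990.

\bibitem{J} James, R. C., {\it Uniformly non-square Banach spaces.} Ann. of Math. 80 (1964), 542--550.

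\bibitem{K} Klartag, B., {\it On nearly radial marginals of high-dimensional probability measures.} J. Eur. Math. Soc. 12 (2010), 723--754. arXiv:0810.4700.

\bibitem{KM} Klartag, B., Moshe, S., {\it A polynomial bound in Dvoretzky's theorem.} Preprint, 2026. arXiv:2610.03204.

\bibitem{L} Ledoux, M., {\it The concentration of measure phenomenon.} Math. Surveys and Monographs 89, Amer. Math. Soc., 2001.

\bibitem{LT} Ledoux, M., Talagrand, M., {\it Probability in Banach spaces.} Springer, 1991.

\bibitem{MS} Milman, V. D., Schechtman, G., {\it Asymptotic theory of finite dimensional normed spaces.} Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{T} Talagrand, M., {\it Embedding of $\ell_k^\infty$ and a theorem of Alon and Milman.} Geometric aspects of functional analysis (Israel, 1992--1994), Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 289--293.

\end{thebibliography}

\end{document}
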